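\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[a4paper,margin=0.8in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
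\newcommand{\nn}{\mathsf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}

\title{Disjointness of clusters and two-arm exponent\\ in the three-dimensional Brownian loop soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the clusters of a Brownian loop soup in $\R^3$ up to and including the critical intensity $\alpha_c$. For every $\alpha\le\alpha_c$, we show that they are bounded, locally finite and have pairwise disjoint closures. This gives a three-dimensional counterpart of the Sheffield--Werner construction of conformal loop ensembles, and shows that the phase transition is discontinuous.

We also compute a critical exponent. The probability that two distinct clusters cross an annulus of radii $r$ and $1$ is at most $r^{3-o(1)}$ at every intensity, and equals $r^{3+o(1)}$ at $\alpha_c$. Finally, the percolation threshold of the loops with diameter in $[1,R]$ converges to $\alpha_c$ more slowly than any power of $R$.
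\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given an open set $D\subset\R^d$ and $\alpha>0$, the Brownian loop soup $\Lc_D^\alpha$ of Lawler and Werner \cite{LW} is the Poisson point process of loops contained in $D$ whose intensity is $\alpha$ times
\[
\mu(\d\ell)=\int_{\R^d}\d x\int_0^\infty\frac{\d t}{t}\,(2\pi t)^{-d/2}\,\P^{t,x,x}(\d\ell).
\]
Here $\P^{t,x,x}$ is the law of a Brownian bridge of duration $t$ from $x$ to $x$. A \emph{chain} is a finite sequence of loops in which consecutive loops intersect. Two loops are in the same \emph{cluster} if a chain joins them. Clusters are nontrivial only when $d\le3$.

In the unit disc, Sheffield and Werner \cite{SW} established the following dichotomy:
\begin{itemize}
\item if $\alpha>1/2$, all the loops form one cluster;
\item if $\alpha\le1/2$, there are infinitely many clusters. The outer boundaries of the outermost ones are disjoint simple loops, which form a conformal loop ensemble CLE$_\kappa$ with $\kappa\in(8/3,4]$.
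\end{itemize}
In the second phase, Jego, Lupu and Qian \cite{JLQ} showed that a cluster crosses an annulus of aspect ratio $r$ with probability $|\log r|^{-1+\alpha+o(1)}$; see \cite{Eng} for a sharper form. For two clusters, the decay is polynomial with exponent $(64-(\kappa-4)^2)/(8\kappa)$ \cite{GNQ}. This exponent decreases with $\alpha$ and reaches $2$ at the critical point. These results rely on SLE or on other planar tools.

The three-dimensional soup is M\"obius invariant and also has a phase transition \cite{JL}. Write $\Lc^\alpha=\Lc^\alpha_{\R^3}$, and let $\alpha_c\in(0,\infty)$ be the threshold for the existence of an unbounded cluster. Gao \cite{Gao} recently proved that the loops form a single cluster when $\alpha>\alpha_c$, and that crossing probabilities decay polynomially when $\alpha<\alpha_c$. He left open which behaviour holds at $\alpha_c$. To our knowledge, it was also unknown at every intensity whether two clusters can touch. The purpose of this paper is to answer both questions and to compute the two-arm exponent at $\alpha_c$.

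\subsection{Main results}

\begin{notation}
We write $B(x,r)$ for open balls of $\R^3$, $B_r=B(0,r)$ and $A(x;r,R)=\bar B(x,R)\setminus B(x,r)$. A family of loops \emph{crosses} an annulus if it meets both boundary spheres. We denote by $q_\alpha(r)$ the probability that a cluster of $\Lc^\alpha$ crosses $A(0;r,1)$.
\end{notation}

By \cite{JL}, $q_\alpha(r)=r^{\xi(\alpha)+o(1)}$ as $r\to0$, for some $\xi(\alpha)\in[0,1)$. Our first result describes the whole phase $\alpha\le\alpha_c$.

\begin{theorem}\label{T:main}
Let $0<\alpha\le\alpha_c$. Then $\xi(\alpha)>0$. Moreover, for every open set $D\subset\R^3$, almost surely:
\begin{enumerate}
\item[(i)] all clusters of $\Lc_D^\alpha$ are bounded, and for every $d>0$, each compact subset of $D$ meets only finitely many clusters of diameter at least $d$;
\item[(ii)] the closures in $D$ of distinct clusters are disjoint.
\end{enumerate}
\end{theorem}

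The closures of the clusters of $\Lc^\alpha$ therefore form a M\"obius invariant ensemble of disjoint continua. Since $q_\alpha\equiv1$ for $\alpha>\alpha_c$, the transition is discontinuous. The dimension formula of \cite[Theorem 1.1]{Gao} now applies at $\alpha_c$ as well: critical clusters have dimension $3-\xi(\alpha_c)\in(2,3)$.

Our second result concerns two clusters. For $U\subset\R^3$, say that two loops are \emph{$U$-adjacent} if they share a point of $U$. This defines $U$-connected loops and \emph{$U$-clusters}. With $A=A(x;r,R)$, let
\[
T(x;r,R)=\{\text{two distinct $A$-clusters cross }A\},
\]
and let $\pi_\alpha(r)$ be the probability of $T(0;r,1)$ for $\Lc^\alpha$.

\begin{theorem}\label{T:twoarm}
For every $\alpha>0$, $\pi_\alpha(r)\le r^{3-o(1)}$ as $r\to0$. At the critical intensity,
\[
\pi_{\alpha_c}(r)=r^{3+o(1)}\qquad\text{as }r\to0.
\]
\end{theorem}

The exponent is thus explicit even though $\alpha_c$ is not. Finally, let $\alpha_c(R)$ be the percolation threshold of the loops with diameter in $[1,R]$. It decreases to $\alpha_c$ as $R\to\infty$ \cite{JL,Gao}.

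\begin{theorem}\label{T:slow}
As $R\to\infty$, $\alpha_c(R)-\alpha_c=R^{-o(1)}$.
\end{theorem}

In other words, the range of scales needed to percolate at intensity $\alpha_c+\eta$ grows faster than any power of $1/\eta$.

\paragraph*{Related works}
The existence of $\xi$ is due to Jego and Lupu \cite{JL} and to Cai and Ding (see \cite{CD}). Gao \cite{Gao} shows that, when $\xi(\alpha)>0$, a crossing cluster has large capacity with positive conditional probability. His proof that the thresholds coincide uses an increase of the intensity, so it does not reach $\alpha_c$. Local cut points are studied in \cite{GLL}. Cai and Ding \cite{CD} show that critical metric graph clusters on $\Z^3$ converge to a nontrivial gluing of the clusters of $\Lc^{1/2}$. Discontinuous transitions for the vacant set of scale invariant soups were obtained by Broman and Camia \cite{BC}.

\subsection{Outline of the proof and further results}

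As emphasised in \cite{JL}, a long cluster might a priori be almost one-dimensional, and hence invisible to the other loops. We first exclude this without knowing which phase we are in.

\begin{theorem}\label{T:thick}
Let $\alpha,p>0$. With probability $1-O(\delta^p)$, every cluster of $\Lc^\alpha_{B_4}$ that meets $B_2$ and has diameter larger than $1/2$ contains a loop of diameter at least $\delta$.
\end{theorem}

As in \cite{JLQ}, we project radially and view the loops as a random covering of an interval. The loops attached to a cluster at $m$ different scales multiply its capacity by a factor of order $m$, which allows an induction on scales (Section \ref{S:thick}).

The quantity $r^{-3}\pi_\alpha(r)$ counts the boxes of size $r$ in which one more loop could merge two large clusters. If it grew polynomially, a second moment argument would produce arbitrarily small loops whose removal splits a large cluster. This is impossible because chains are finite (Section \ref{S:upper}). The resulting upper bound leads to a finite-size criterion, which shows that the supercritical phase is open (Section \ref{S:phase}).

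The upper bound only says that two clusters touch on a set of dimension zero. To show that this set is empty, we plug small copies of a hypothetical touching pair between two clusters (Section \ref{S:disjoint}).

Finally, if $r^{-3}\pi_\alpha(r)$ decayed polynomially, the soup would be stable under an increase of $\alpha$, which cannot happen at $\alpha_c$ (Section \ref{S:stable}). This step is in the spirit of Kesten's near-critical theory \cite{Kes}.

In the physics literature, a marginal exponent together with a superpolynomial length scale signals the merging of two fixed points \cite{KLSS}. That picture suggests that the two-arm exponent exceeds $3$ for all $\alpha<\alpha_c$, and that $\alpha_c(R)-\alpha_c$ is of order $(\log R)^{-2}$. We do not prove either statement.

\section{Preliminaries}

When we speak of diameters, closures or capacities, we identify a family of loops with the union of their ranges. We write $E^\eps$ for the open $\eps$-neighbourhood of $E$, and $\Lc_{\ge\eps}$, $\Lc_{\le\eps}$ for truncations by diameter. We denote by $\cp$ the capacity for the kernel $1/|x-y|$; it is at most the diameter. The measure $\mu$ is invariant under similarities, and the loops of diameter at least $\eps\le1$ meeting $B_1$ have mass $O(\eps^{-3})$. We use the FKG inequality and the Mecke formula \cite{LP}, and the following results of \cite{JL}.
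\begin{enumerate}
\item[(F1)] $0<\alpha_c<\infty$, and for each $\alpha$, either $q_\alpha\equiv1$ or $\xi(\alpha)>0$ (Theorems 1.2 and 1.4 there, and the zero-one law stated before them).
\item[(F2)] Up to time change, $\mu$ is invariant under inversions.
\end{enumerate}

Some estimates must be uniform over a class of soups. Fix $0<a\le a'$, on which constants may depend. For $\eps\ge0$, an \emph{$\eps$-soup} is a Poisson process of intensity $f\mu$, where $f=0$ on loops of diameter less than $\eps$ and $a\le f\le a'$ on the other loops.

If a chain crosses an annulus $A$, its union contains a path that crosses $A$ within $A$. The loops of the chain that meet this path are $A$-connected. Hence
\begin{equation}\label{E:local}
\text{if two distinct $U$-clusters cross $A(x;r,R)\subset U$, then $T(x;r,R)$ holds.}
\end{equation}
In particular, shrinking the annulus enlarges the event $T$. We write $T(r,R)=T(0;r,R)$.

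\subsection{Capacity of Brownian loops}

\begin{lemma}\label{L:hit}
Let $U$ be a bounded connected open set and let $K\subset U$ be compact. There is $c>0$ such that, for all Borel sets $E_1,E_2\subset K$,
\[
\mu\big(\ell\subset U:\ \ell\text{ meets }E_1\text{ and }E_2,\ \cp(\ell)\ge c\big)\ge c\,\cp(E_1)\cp(E_2).
\]
\end{lemma}

\begin{proof}
Fix a closed ball $K'\subset U$ and run a Brownian motion for unit time, starting from Lebesgue measure on $K'$. Consider the event that it stays in $U$, ends in $K'$ and hits a compact set $E\subset K$. This event has mass at least $c\cp(E)$, by the second moment method applied to the additive functional of the equilibrium measure of $E$ (see \cite[Chapter 8]{MP}). If we require capacity at least $c$ instead of hitting $E$, the mass is positive for small $c$. Now build a loop from three such paths joined by three bridges in $U$. The killed heat kernel is bounded below on $K'\times K'$ for times in $[1,2]$, which gives the claim.
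\end{proof}

Set $w(s)=\log^{-2}(1/s)$.

\begin{lemma}\label{L:regular}
For every $p$, the loops $\ell\subset B_4$ of diameter at least $s$ such that $\cp(\ell\cap B(y,s))<sw(s)$ for some $y\in\ell$ have mass $O(s^p)$.
\end{lemma}

\begin{proof}
Let $u=s^2\log^{-3/2}(1/s)$. Loops of duration at most $u$ and diameter at least $s$ have mass $O(s^p)$. Cut a loop of duration $t\ge u$ into $O(t/u)$ pieces with durations in $[u/4,u/2]$. The law of each piece is at most a constant times the law of a Brownian path $X$ of that duration $v$.

This path has diameter at least $s$ with probability at most $Ce^{-cs^2/u}$. Kac's formula gives $\E[(\int_0^v|X_t-X_0|^{-1}\d t)^n]\le n!(C\sqrt v)^n$. By Jensen's inequality, the energy of the occupation measure, divided by $v^{3/2}$, has an exponential moment. Thus the capacity is less than $\sqrt u/\lambda$ with probability at most $Ce^{-c\lambda}$. Take $\lambda=\log^{5/4}(1/s)$, so that $\sqrt u/\lambda=sw(s)$, and use a union bound over the pieces.
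\end{proof}

\subsection{Markov property in a ball}

Let $B=B(x,R)$. An \emph{inner path} of a loop starts when the loop, coming from $B^c$, first hits $\bar B(x,R/2)$. It ends at the next exit from $B$. Let $m(B)$ be the total number of inner paths in the soup. The loops with exactly $j\ge1$ inner paths have positive mass at most $C2^{-j}$, since each return to the smaller ball has probability $1/2$.

Let $\Fc_B$ be generated by the loops not contained in $B$, with their inner paths erased. Suppose that $f$ is constant on loops of diameter at least $R/2$. The usual excursion decomposition of $\mu$ shows that, given $\Fc_B$, the loops contained in $B$ form an independent soup, and the inner paths are independent Brownian motions conditioned on their exit points.

A \emph{boundary condition} $\beta$ consists of the endpoints of $|\beta|$ inner paths, together with a partition recording which paths belong to the same loop. We write $\P_\beta$ for the conditional law when $B=B_1$. The paths of one block are treated as one loop, by joining them arbitrarily outside $B_{1/2}$. The Markov property also holds under $\P_\beta$ in smaller balls, and in two disjoint balls simultaneously.

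Fix an integer $k\ge10$ and set
\[
W(B)=(1+m(B))^k,\qquad W(\beta)=(1+|\beta|)^k.
\]
An event is \emph{$\rho$-inner} if it is determined by the parts of the loops in $\bar B_\rho$.

\begin{lemma}\label{L:markov}
The following hold uniformly over $\eps$-soups with $f$ constant and positive on loops of diameter at least $1/2$.
\begin{enumerate}
\item[(a)] For $s\le1/4$ and $p\ge1$, $\E_\beta[W(B_s)^p]\le C_p(1+s|\beta|)^{kp}$.
\item[(b)] If $E$ is $\rho$-inner with $\rho\le1/4$, then $\P_\beta(E)\le C_{|\beta|}\P(E)$ and $\P_\beta(E)\le CW(\beta)(\P(E)+\rho^k)$.
\item[(c)] There is $C_*$ such that, for each $L\ge8$,
\[
\E_\beta[\one_EW(B_{1/L})]\le C_*L^{-k}W(\beta)
\]
holds for all $E$ when $|\beta|\ge L$. It holds for all $\beta$ when $E$ is $\frac14$-inner and $\P(E)\le\tau(L)$, for some $\tau(L)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the part of an inner path between its first and last visits to $\bar B_{1/4}$, which may be empty. By Harnack's inequality and a last exit decomposition, its law is within universal multiplicative constants of a fixed law, whatever the endpoints.

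Each path therefore contributes at least $j\ge1$ to $m(B_s)$ with probability at most $Cs2^{-j}$. The soup in $B_1$ contributes a compound Poisson variable with bounded moments. Rosenthal's inequality gives (a).

The laws of $\frac14$-inner events under two boundary conditions with the same block sizes are comparable within a factor $C^{|\beta|}$. Under $\P$, any given block sizes occur with probability bounded below. This proves the first bound in (b). For the second, at least $k$ paths hit $\bar B_\rho$ with probability at most $(C|\beta|\rho)^k$. Otherwise, sum over the set of paths that hit $\bar B_\rho$, discard the other paths, and apply the first bound.

For $|\beta|\ge L$, (c) follows from (a). For $|\beta|<L$, it follows from (a), (b) and Cauchy--Schwarz.
\end{proof}

\section{Large clusters contain large loops}\label{S:thick}

This section proves the following uniform version of Theorem \ref{T:thick}.

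\begin{proposition}\label{P:thick}
Theorem \ref{T:thick} holds for every $\eps$-soup $\Kc$, with constants independent of $\eps$ and $f$.
\end{proposition}

\begin{proof}
If the conclusion fails for a $0$-soup, then it fails for all its sufficiently fine truncations. By Fatou's lemma we may assume that $0<\eps<\delta$, with $\delta$ small.

Call a cluster of $\Kc_{B_4}$ large if its diameter exceeds $1/2$. Let $H(s,R)$ be the event that every large cluster $\Cc$ meeting $B_R$ contains a loop of diameter at least $s^2$ and satisfies
\[
\cp(\Cc\cap B(y,s))\ge sw(s)\qquad\text{for all }y\in\Cc\cap B_R.
\]
By Lemma \ref{L:regular}, $H(\eps,3)$ fails with probability $O(\eps^p)$. We will show that, for small $s\ge\eps$ and $R\le3$,
\begin{equation}\label{E:step}
\P\big(H(s,R)\setminus H(\sqrt s,R-\sqrt s)\big)\le\exp(-s^{-1/4}).
\end{equation}
The proposition follows by applying this along $s_i=\eps^{2^{-i}}$ until $s_i^2\ge\delta$ for the first time. At that point $s_i\le\delta^{1/4}$, so the radius is still at least $2$.

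Write $\sigma=\sqrt s$ and $w=w(s)$, so that $w(\sigma)=4w$. Take $O(\sigma^{-3})$ points $x\in B_{R-\sigma}$ such that the balls $B(x,\sigma/4)$ cover $B_{R-\sigma}$. Fix one of them, assume $H(s,R)$, and let $\Cc$ be a large cluster meeting $B(x,\sigma/4)$. We need to show that $\Cc$ has capacity at least $4\sigma w$ in $B(x,\sigma/2)$.

Let $c_0$ be the constant of Lemma \ref{L:hit} for the unit cube in $B_4$. Let $m$ be a large constant, fixed below, and set $t_j=2^js/c_0$ for $1\le j\le m$. For each $j$, place $n_j=\lfloor\sigma w/(4t_j)\rfloor$ disjoint intervals of length $t_j/w$ in $[\sigma/4,\sigma/2]$. For such a \emph{$j$-window} $I$, let $G_I$ be the family of loops with capacity at least $c_0t_j$ and diameter at most $8t_j$ on which $|\cdot-x|$ stays in the middle half of $I$. These loops have diameter at least $s\ge\eps$.

\emph{Step 1: each window offers a chance.}
The cluster meets every sphere centred at $x$ with radius in $I$. Choose points $y_1,\dots,y_n\in\Cc$ whose distances to $x$ are spaced by $4s$ in the middle quarter of $I$, with $n$ of order $t_j/(sw)$. Each set $\Cc\cap B(y_l,s)$ carries a measure of mass $sw/2$ and potential at most $1$. The sum of these measures has potential at most $C+Cw\log n\le C$, so its support has capacity at least $ct_j$. Cut it into cubes of side $t_j$. Subadditivity of capacity and Lemma \ref{L:hit} give
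\begin{equation}\label{E:window}
\mu(\ell\in G_I:\ell\text{ meets }\Cc)\ge c_1,
\end{equation}
with $c_1$ independent of $m$ once $s$ is small.

\emph{Step 2: many chances are taken.}
Let $G$ be the union of the $G_I$ over a fixed set of at least $n_j/2$ of the $j$-windows. A cluster with no loop in $G$ is a cluster of $\Kc_{B_4}\setminus G$ that no loop of $\Kc\cap G$ meets. Condition on $\Kc\setminus G$, and note that $\Cc$ contains a loop of diameter at least $s^2$. By \eqref{E:window}, the probability that $H(s,R)$ holds and some $\Cc$ as above has no loop in $G$ is at most $Cs^{-6}e^{-ac_1n_j/2}$.

For a small constant $c_2$, there are at most $e^{ac_1n_j/4}$ ways to discard at most $c_2n_j$ windows. Also $n_j\ge s^{-1/3}$. Hence, outside an event of probability $\exp(-s^{-1/4})$, the following holds for all $x$, $\Cc$ and $j$: at least $c_2n_j$ of the $j$-windows contain a loop $\ell_I\in\Cc\cap G_I$. In particular, $\Cc$ contains a loop of diameter at least $\sigma^2$.

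\emph{Step 3: the scales add up.}
Put on $\ell_I$ a measure $\nu_I$ of mass $c_0t_j$ and potential at most $1$. The total mass $M$ of these measures is at least $cm\sigma w$.

Let $I$ be a $j$-window and let $i\le j$. The mutual energy of $\nu_I$ with the measure of any $i$-window is at most $t_i$. Since $8t_j\le t_i/w$, apart from four $i$-windows, the loop in the $l$-th nearest one is at distance at least $clt_i/w$ from $\ell_I$. The mutual energy of $\nu_I$ with all the $i$-windows is thus at most $Ct_i+Ct_jw\log(1/s)$. Summing over $i\le j$ gives at most $Ct_j$, as soon as $mw\log(1/s)\le1$.

The total energy is therefore at most $CM$, and the capacity is at least $cm\sigma w$, with $c$ independent of $m$. Taking $m=\lceil4/c\rceil$ proves \eqref{E:step}.
\end{proof}

\begin{corollary}\label{C:anchor}
Let $K$ be bounded and $d,p>0$. Uniformly over $\eps$-soups, the following holds with probability $1-O(\delta^p)$. Let $y\in K$, and consider a chain that starts with a loop $\ell\ni y$ and leaves $B(y,d)$. Then some chain joins $\ell$ to a loop of diameter at least $\delta$, and all its loops are contained in $B(y,d)$, except possibly the last one, which then belongs to the original chain.
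\end{corollary}

\begin{proof}
Let $u=d/8>\delta$, and let $x$ be a point of $u\Z^3$ within distance $u$ of $y$. Follow the chain up to the first loop that has diameter at least $\delta$ or leaves $B(y,u)$. If that loop has diameter at least $\delta$, we are done. Otherwise all the loops so far lie in $B(x,4u)\subset B(y,d)$. Apply Proposition \ref{P:thick} in each of the finitely many balls $B(x,4u)$.
\end{proof}

We will refer to the following consequence as \emph{local finiteness}. For a compact set $K$ in the interior of $U$, only finitely many $U$-clusters of diameter at least $d$ meet $K$, and their number has finite moments of all orders. The same holds for the clusters of $\Lc_U^\alpha$ when $U$ is open.

\section{Upper bound on the two-arm probability}\label{S:upper}

In this section $\Lc=\Lc^\alpha$, with $\alpha>0$ arbitrary. For $r\le1/8$, define
\[
\psi(r)=\sup_\beta\,W(\beta)^{-1}\,\E_\beta\big[\one_{T(r,1/4)}W(B_r)\big].
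\]
This function is bounded by Lemma \ref{L:markov}(a), and $\pi_\alpha(4r)\le C\psi(r)$. The event $T(r,1/4)$ is $\Fc_{B_r}$-measurable, so the Markov property gives $\psi(rr')\le\psi(r)\psi(r')$. Hence $\psi(r)=r^{\zeta+o(1)}$ for some $\zeta\in[0,\infty]$. The first part of Theorem \ref{T:twoarm} follows from the next statement.

\begin{proposition}\label{P:upper}
We have $\zeta\ge3$.
\end{proposition}

\begin{proof}
Suppose that $\zeta<3$, and choose $\gamma\in(\zeta,3)$ with $2\gamma-\zeta<3$. Since $r^{-\gamma}\psi(r)\to\infty$, there is a sequence of values $r\to0$ along which
\begin{equation}\label{E:record}
\psi(Lr)\le2L^\gamma\psi(r)\qquad\text{for all }1\le L\le1/(8r).
\end{equation}
We work along this sequence. Note that $N:=r^{-3}\psi(r)\to\infty$.

\emph{Step 1: first moment.}
Let $G_r$ be the event that $W(B_r)\le1/\kappa$ and that every $A(0;r,4r)$-cluster crossing that annulus has capacity at least $\kappa r$ in it. By local finiteness, $\P(G_r)\to1$ as $\kappa\to0$, uniformly in $r$. Fix $L\ge16$ with $2C_*L^{\gamma-k}\le1/4$, and then $\kappa$ with $\P(G_r^c)\le\tau(L)$.

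If $|\beta|\ge L$, the Markov property in $B_{1/L}$, Lemma \ref{L:markov}(c) and \eqref{E:record} give
\[
\E_\beta[\one_{T(r,1/4)}W(B_r)]\le C_*L^{-k}W(\beta)\psi(Lr)\le\tfrac14W(\beta)\psi(r).
\]
For any $\beta$, the Markov property in $B_{Lr}$ gives the same bound for $\E_\beta[\one_{T(r,1/4)\setminus G_r}W(B_r)]$. Now choose $\beta$ that achieves half of the supremum defining $\psi(r)$. Then $|\beta|<L$ and $\P_\beta(T(r,1/4)\cap G_r)\ge\kappa\psi(r)/4$. By Lemma \ref{L:markov}(b),
\begin{equation}\label{E:first}
\P(T(r,1/4)\cap G_r)\ge c\psi(r).
\end{equation}

\emph{Step 2: second moment.}
For $x\in\Lambda=r\Z^3\cap B_{1/100}$, let $T_x=T(x;10r,1/20)$, and set $X=\sum_x\one_{T_x}$. By \eqref{E:record}, $\P(T_x)\le C\psi(r)$.

Let $s=|x-y|\ge240r$. The event $T_x\cap T_y$ implies $T(x;10r,s/12)$, $T(y;10r,s/12)$ and $T(x;2s,1/20)$. Apply the Markov property in $B(x,s/3)$ and $B(y,s/3)$, and then H\"older's inequality. For every $\eta>0$,
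\[
\P(T_x\cap T_y)\le\psi(30r/s)^2\,\E\big[\one_{T(x;2s,1/20)}W(B(x,s/3))W(B(y,s/3))\big]\le C_\eta\,\psi(r)^2s^{\zeta-\eta-2\gamma}.
\]
For small $\eta$, the last power is integrable in $\R^3$ near $0$. Pairs at distance less than $240r$ contribute $O(N)$. Hence
\begin{equation}\label{E:second}
\E[X^2]\le CN^2.
\end{equation}

\emph{Step 3: small pivotal loops.}
Let $U=\bar B_{1/8}$ and $S=A(0;1/20,1/10)$. Call a $U$-cluster \emph{long} if it crosses $S$. Only finitely many $S$-clusters cross $S$; let $\Ac$ contain one loop from each. Let $\Ac'\supset\Ac$ be a finite set of loops such that any two $U$-connected members of $\Ac$ are $U$-connected within $\Ac'$. Neither set depends on $r$.

Let $\Gamma_x$ be the family of loops in $B(x,9r)$ with capacity at least $cr$, where $c$ comes from Lemma \ref{L:hit} for $\bar B_4\subset B_9$. Then $\mu(\Gamma_x)\le C$. Define
\begin{align*}
Y&=\sum_{x\in\Lambda}\mu(\ell\in\Gamma_x:\ell\text{ meets two distinct long $U$-clusters of }\Lc),\\
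Z&=\sum_{x\in\Lambda}\#\{\ell\in\Lc\cap\Gamma_x:\ell\text{ meets two distinct long $U$-clusters of }\Lc\setminus\{\ell\}\}.
\end{align*}
By the Mecke formula, $\E Z=\alpha\E Y$.

Suppose that the event in \eqref{E:first}, translated to $x$, occurs. Put $A=A(x;r,1/4)$, which contains $U\setminus B(x,r)$. In each of the two crossing $A$-clusters, follow a crossing path from $\partial B(x,r)$ until it leaves $B_{1/10}$. This shows that, for $i=1,2$, a family with capacity at least $\kappa r$ in $\bar B(x,4r)$ is $(U\cap A)$-connected to some $a_i\in\Ac$. The loops $a_1$ and $a_2$ are not $A$-connected.

If they are not $U$-connected, Lemma \ref{L:hit} shows that $x$ contributes at least $c\kappa^2$ to $Y$. Otherwise, two loops of $\Ac'$ have a nonempty intersection in $U$ that is contained in $B(x,r)$. This second case occurs for at most $C|\Ac'|^2$ values of $x$. Therefore
\[
cN\le C\,\E Y+\E\min(X,C|\Ac'|^2).
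\]
The last term is $o(N)$ by \eqref{E:second}, because $N\to\infty$. So $\E Z\ge cN$.

On the other hand, let $\ell\in\Gamma_x$ be counted in $Z$. Then $T_x$ holds by \eqref{E:local}. Since $\ell$ avoids $S$, each of the two long clusters contains a member of $\Ac$. These two members are $U$-connected only through $\ell$, so $\ell\in\Ac'$. As $\Ac'$ is finite, $Z=0$ for all small $r$, almost surely. The number $n_x=\#(\Lc\cap\Gamma_x)$ is independent of $T_x$. Hence, for every $M$,
\[
\E Z\le M\,\E[X^2]^{1/2}\,\P(Z\ne0)^{1/2}+CN\,\E[n_0\one_{n_0>M}].
\]
Letting $r\to0$ and then $M\to\infty$ gives $\E Z=o(N)$, a contradiction.
\end{proof}

\begin{corollary}\label{C:dim}
Let $\alpha>0$ and let $U$ be a closed ball or annulus. Almost surely, the closures of any two distinct $U$-clusters meet the interior of $U$ together on a set of Hausdorff dimension zero.
\end{corollary}

\begin{proof}
Let $z$ be a common point of the two closures in the interior of $U$. For a small rational $d$ and all small $r$, the event $T(x;2r,d)$ holds at the point $x\in r\Z^3$ nearest to $z$. The expected number of such points $x$ in a bounded set is at most $r^{-o(1)}$.
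\end{proof}

We will use several times that a closed set of dimension zero does not disconnect a connected open subset of $\R^3$.

\section{The critical point is subcritical}\label{S:phase}

For $\alpha>\alpha_c$, the following statement is contained in \cite{JL,Gao}. The point here is that we never increase the intensity.

\begin{proposition}\label{P:unique}
Suppose that $q_\alpha\equiv1$. Then, for every connected open set $D$, the soup $\Lc_D^\alpha$ is almost surely a single cluster. Moreover, $\alpha_c(R)<\alpha$ for some $R$.
\end{proposition}

\begin{proof}
Let $B$ be an open ball and let $U$ be a larger concentric closed ball. Let $d>0$ be smaller than the difference of their radii. Almost surely, all annuli with rational parameters are crossed. By local finiteness, $B$ is therefore covered by the closures $F_1,\dots,F_n$ of finitely many $U$-clusters, namely those of diameter at least $d/2$ that meet $B$.

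By Corollary \ref{C:dim}, removing the sets $F_i\cap F_j$, $i\ne j$, from $B$ leaves a connected dense set. The $F_i$ partition it into relatively closed pieces, so one $F_i$ contains $B$. Any loop meeting $B$ then shares a nontrivial continuum with $F_i$, and by Corollary \ref{C:dim} it belongs to that cluster. Thus all the loops meeting $B$ are $U$-connected.

If $U\subset D$, then with positive probability no loop meets both $U$ and $D^c$. This event is independent of $\Lc_D^\alpha$. So the same conclusion holds almost surely for $\Lc_D^\alpha$, and the first claim follows by connectedness of $D$.

Declare $z\in\Z^3$ open if $B(z,1/2)$ contains a loop of diameter at least $\delta$, and all loops of diameter at least $\delta$ in $B(z,2)$ are joined by chains of loops in $B(z,2)$ of diameter at least $\eps$. By the first claim, this has probability close to $1$ if we choose $\delta$ and then $\eps$ small. The probability is continuous in $\alpha$, and the process has finite range of dependence. By \cite{LSS}, the open sites percolate at some intensity $\alpha'<\alpha$. Hence $\alpha_c(4/\eps)\le\alpha'$.
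\end{proof}

\begin{corollary}\label{C:sub}
We have $\xi(\alpha)>0$ if and only if $\alpha\le\alpha_c$, and $\alpha_c(R)\to\alpha_c$ as $R\to\infty$. Moreover, let $\alpha\le\alpha_c$, let $K$ be bounded and let $d>0$.
\begin{enumerate}
\item[(a)] With positive probability, all clusters of $\Lc^\alpha$ meeting $K$ have diameter less than $d$.
\item[(b)] Almost surely, the same is true of $\Lc^\alpha_{\le\eps}$ for all small $\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $q_\alpha\equiv1$, then $\alpha>\alpha_c(R)\ge\alpha_c$ for large $R$. Otherwise $\xi(\alpha)>0$ by (F1), so all clusters are bounded and $\alpha\le\alpha_c$. For (a), cover $K$ by balls so small that each has a positive probability of not being connected to distance $d/3$, and use FKG. The event in (b) is a tail event, and it has positive probability by (a).
\end{proof}

Together with local finiteness, this proves all of Theorem \ref{T:main} except (ii).

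\section{Clusters do not touch}\label{S:disjoint}

Let $\alpha\le\alpha_c$ and $\Lc=\Lc^\alpha$. A \emph{pair} $\bC=(\Cc_1,\Cc_2)$ consists of two distinct clusters of $\Lc$. Its \emph{touching set} is $\Tc(\bC)=\overline{\Cc_1}\cap\overline{\Cc_2}$. Let $\nn$ be the intensity measure of pairs, so that $\nn(\mathcal X)$ is the expected number of pairs in $\mathcal X$. We assume, for a contradiction, that
\begin{equation}\label{E:assume}
\nn(\Tc\ne\varnothing)>0.
\end{equation}

\subsection{Plugs and ports}

Let $S$ be a connected open set, and let $F_1,F_2$ be closed sets that each contain a nontrivial continuum in $S$. Suppose that $F_1\cap F_2\cap S$ has dimension zero. Then there is a \emph{free arc} in $S$: a simple polygonal arc from $F_1\setminus F_2$ to $F_2\setminus F_1$ whose other points avoid $F_1\cup F_2$. Indeed, join these two sets within $S\setminus(F_1\cap F_2)$, and keep the part between the last visit to $F_1$ and the next visit to $F_2$. A free arc can be rerouted at will near any of its interior points. If $F_i$ is the closure of a union of loops, then this union has positive capacity in every neighbourhood of the corresponding endpoint.

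Let $U_1,U_2$ be bounded connected open sets with $\dist(U_1,U_2)>5\eps$. We say that $(\Cc_1,\Cc_2)$ is \emph{accessible via $(U_1,U_2,\eps)$} if
\[
\cp(\Cc_i\cap U_i)\ge\eps\quad\text{and}\quad\dist(\Cc_i,U_{3-i})>5\eps,\qquad i=1,2.
\]
Let $e=(1,0,0)$.

\begin{lemma}\label{L:plug}
There exist $\delta\in(0,1/10)$ and sets $V_1,V_2$, whose parts outside $B_1$ are thin tubes around $[e,2e]$ and $[-2e,-e]$, with the following property. Call a pair a \emph{plug} if its closures lie in $B_1$ and it is accessible via $(V_1,V_2,\delta)$. Then $\nn(\bC\text{ is a plug},\ \Tc\ne\varnothing)>0$.
\end{lemma}

\begin{proof}
By Corollary \ref{C:dim}, every pair has a free arc. We may reroute it through a rational point $p$, along a segment parallel to $e$. By \eqref{E:assume}, some deterministic $p$ works for a set of touching pairs of positive measure.

Translate $p$ to $0$ and invert, using (F2). We obtain touching pairs with bounded closures. The two closures are joined to infinity by disjoint arcs, each avoiding the other closure, which end with opposite rays of $\R e$. Rescale so that the closures and the non-straight parts lie in $B_1$, and reflect if necessary. Thin tubes around these arcs can be chosen from a countable family, so one choice has positive measure.
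\end{proof}

\begin{definition}
A \emph{port} $P=(\phi,U_1,U_2,\eps)$ consists of a map $\phi(y)=p+2^{-l}y$, with $l\ge0$ an integer and $p\in2^{-l}\Z^3$, and of a triple $(U_1,U_2,\eps)$ as above such that
\[
\eps\le2^{-l}\delta,\qquad U_i\cap\phi(B_{3/2})=\phi(V_i\cap B_{3/2}).
\]
Its \emph{support} is $\phi(B_2)\cup U_1^{6\eps}\cup U_2^{6\eps}$. A pair \emph{has the port} $P$ if it avoids $\phi(B_2)$ and is accessible via $(U_1,U_2,\eps)$.
\end{definition}

Whether a pair has the port depends only on its trace in the support. If $\bD$ is a plug, then $\phi(\bD)$ is also accessible via $(U_1,U_2,\eps)$. For $x\in2^{-j}\Z^3$, we denote by $P_{x,j}$ the image of $P$ under $y\mapsto x+2^{-j}y$. It is again a port.

Two unions of loops whose closures have a free arc in $S$ also have a port supported in $S$. To see this, reroute the arc through a dyadic point, in the direction $\pm e$ that matches the labels. Centre $\phi$ at that point, take $l$ large, and extend the sets $\phi(V_i)$ by thin tubes along the two halves of the arc. Such ports can be chosen from a fixed countable family.

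\subsection{Inserting a plug}

We say that a pair $\bE$ is \emph{obtained by plugging $\bD$ into $\bC$} at the port $P$ if
\[
\Cc_i\cup\phi(\Dc_i)\subset\Ec_i\subset\Cc_i\cup\phi(\Dc_i)\cup U_i^{2\eps},\qquad i=1,2.
\]

\begin{lemma}\label{L:glue}
Let $\mathcal X$ be a set of pairs that have the port $P_{x,j}$, and let $\mathcal X'$ be a set of plugs. Suppose that $\mathcal Y$ contains every pair obtained by plugging an element of $\mathcal X'$ into an element of $\mathcal X$ at this port. Then
\[
\nn(\mathcal Y)\ge c\,\nn(\mathcal X)\,\nn(\mathcal X'),
\]
where $c>0$ depends only on $P$.
\end{lemma}

\begin{proof}
By scaling, we may take $x=0$ and $j=0$. Given a pair sampled from $\nn$, the remaining loops form a soup of the loops that avoid this pair. This follows by marking the largest loop of each cluster, applying the Mecke formula and exploring the clusters generation by generation.

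Let $\mathcal N$ count the choices of $\bC\in\mathcal X$ and $\bD'\in\phi(\mathcal X')$ in $\Lc$ such that all other clusters meeting $U_1^\eps\cup U_2^\eps$ have diameter less than $\eps$. Given $\bC$, realise the remaining loops as the loops of an independent full soup $\Lc'$ that avoid $\bC$. Any pair of $\Lc'$ in $\phi(\mathcal X')$ is then a pair of $\Lc$, because $\bC$ avoids $\phi(B_1)$. Given that pair, the other loops of $\Lc'$ are dominated by a full soup. Corollary \ref{C:sub}(a) therefore gives $\E\mathcal N\ge c\,\nn(\mathcal X)\nn(\mathcal X')$.

Now add two loops $\ell_i\subset U_i^\eps$, with $\ell_i$ meeting both $\Cc_i$ and $\Dc_i'$. By Lemma \ref{L:hit}, the possible $(\ell_1,\ell_2)$ have $\mu\otimes\mu$-mass at least $c$. The margins $5\eps$ ensure that the two enlarged clusters are distinct. They form a pair $\bE\in\mathcal Y$.

This operation can be undone. The loop $\ell_i$ is the only loop of $\Ec_i$ that meets both $\phi(B_1)$ and $\phi(B_2)^c$. After its removal, $\Cc_i$ and $\Dc_i'$ are the only pieces of diameter at least $\eps$. The Mecke formula then yields $\nn(\mathcal Y)\ge c\,\E\mathcal N$.
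\end{proof}

\subsection{Ports are frequent}

Let $x_j(z)$ be a point of $2^{-j}\Z^3$ nearest to $z$.

\begin{lemma}\label{L:ports}
There exist a finite set $\Pc$ of ports supported in $B_9$ and $c>0$ such that the following holds almost surely. For every pair $\bC$ and every $z\in\Tc(\bC)\cap B_1$, the integers $j$ such that $\bC$ has a port $P_{x_j(z),j}$ with $P\in\Pc$ have lower density at least $c$.
\end{lemma}

\begin{proof}
Let $A=A(0;2,12)$ and $S=B_9\setminus\bar B_5$. Finitely many $A$-clusters meet $S$ and have a trace in $A$ of diameter at least $1$. Call $(0,0)$ \emph{good} if, for any two disjoint nonempty subfamilies of these, the two unions have a port in $\Pc$ supported in $S$. By Corollary \ref{C:dim}, free arcs always exist. So the probability of being good is arbitrarily close to $1$ for a suitable finite $\Pc$.

Define good $(x,j)$ by translation and scaling. The trace in $S$ of a cluster of diameter larger than $30$ is the union of the traces of such $A$-clusters. Thus, if $z\in\Tc(\bC)$, $j$ is large and $(x_j(z),j)$ is good, then $\bC$ has one of the required ports.

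Let $L=2^K$, with $K\ge6$ an integer. We claim that almost surely, for all large $n$ and all $z\in B_1$, at least half of the indices $j\in\{K,2K,\dots,nK\}$ have $(x_j(z),j)$ good. Approximate $z$ by the nearest point $z'\in L^{-n-1}\Z^3$. Say that $j$ is bad for $z'$ if $(x,j)$ is not good for some $x\in2^{-j}\Z^3$ within distance $1.1\cdot2^{-j}$ of $z'$.

This event is $\frac14$-inner for the ball $B(z',56\cdot2^{-j})$. It is also measurable with respect to $\Fc_{B'}$, where $B'$ is the concentric ball $L$ times smaller. Choose $\Pc$ so that its probability is at most $\tau(L)$. Apply the Markov property in these nested balls, with Lemma \ref{L:markov}(c) at bad indices and Lemma \ref{L:markov}(a) at the others. A given set of at least $n/2$ indices is bad with probability at most $C^{n+1}L^{-kn/2}$, with $C$ independent of $L$.

There are $2^n$ sets of indices and $O(L^{3n+3})$ points $z'$. Since $k\ge10$, the Borel--Cantelli lemma proves the claim for large $L$.
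\end{proof}

\subsection{Proof of Theorem \ref{T:main}(ii)}

\paragraph{The whole space}
Let $O$ be the set of points of $B_1$ at distance more than $5\delta$ from $V_1\cup V_2$. This open set contains the touching set of every plug. Let $\Lambda_j$ be the set of $x\in2^{-j}\Z^3$ with $\bar B(x,9\cdot2^{-j})\subset O$. For $P\in\Pc$, with parameter $l$, define
\[
m_j(P)=\sum_{x\in\Lambda_j}\nn(\text{plugs that have the port }P_{x,j}).
\]

Take a plug $\bD$ with the port $P_{x',j'}$, $x'\in\Lambda_{j'}$, and plug it into a plug $\bC$ at $P_{x,j}$, $x\in\Lambda_j$. Write $\phi$ for the map of $P_{x,j}$. The result $\bE$ differs from $\bC$ only in a compact subset of $O$, so it is a plug. It coincides with $\phi(\bD)$ in $\phi(O)$, so it has the port $P_{x'',j+l+j'}$, where $x''=\phi(x')\in\Lambda_{j+l+j'}$. Each $x''$ arises from a bounded number of choices $(x,x')$. Lemma \ref{L:glue} therefore gives
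\begin{equation}\label{E:super}
m_{j+l+j'}(P)\ge c\,m_j(P)\,m_{j'}(P).
\end{equation}

For large $j$, a plug with the port $P_{x,j}$ forces $T(x;9\cdot2^{-j},\delta/3)$. The number of plugs has all moments, by local finiteness. Proposition \ref{P:upper} and H\"older's inequality give $m_j(P)\le2^{o(j)}$. If $c\,m_j(P)>1$ for some $j$, then \eqref{E:super} would give exponential growth. Hence $m_j(P)\le1/c$ for all $j$.

Let $m_j^*$ be defined like $\sum_{P\in\Pc}m_j(P)$, but counting at $x$ only the plugs that also have a touching point in $\bar B(x,2^{-j})$. By Lemma \ref{L:ports} and Fatou's lemma,
\[
0<c\int_{\text{plugs}}\#\Tc\,\d\nn\le\liminf_{n\to\infty}\frac1n\sum_{j\le n}m_j^*<\infty.
\]
In particular, $\#\Tc$ is integrable over plugs, and $m_j^*$ does not tend to $0$.

Now insert a touching plug at each of the ports counted by $m_j^*$. The result has two distinct touching points in $B(x,9\cdot2^{-j})$: the old one, and one inside the inserted plug. By Lemmas \ref{L:plug} and \ref{L:glue},
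\[
c\,m_j^*\le\int_{\text{plugs}}\#\big\{x\in\Lambda_j:\ \#(\Tc\cap B(x,9\cdot2^{-j}))\ge2\big\}\,\d\nn.
\]
The integrand is at most $C\#\Tc$, and it vanishes for large $j$ when $\Tc$ is finite. By dominated convergence, $m_j^*\to0$. This contradiction shows that \eqref{E:assume} is false.

\paragraph{General domains}
Suppose that two clusters $\Cc_1,\Cc_2$ of $\Lc_D$ touch at a point $z\in D$. Take $d$ such that $\bar B(z,4d)\subset D$ and both clusters have diameter larger than $8d$. Let $K\subset D$ be the union of $\bar B(z,4d)$ and of the finitely many loops of $\Lc_D$ of diameter at least $d$ that meet this ball. By Corollary \ref{C:sub}(b), for small $\eps$ the clusters of $\Lc_{\le\eps}$ meeting $K$ have diameter less than $\min(d,\dist(K,D^c))$.

Every loop of $\Cc_i$ that meets $B(z,d)$ is then joined, through loops of $\Lc_{\le\eps}$, to one of finitely many larger loops of $\Cc_i$ contained in $K$. So there is a loop $\ell_i\in\Cc_i$, $\ell_i\subset K$, whose cluster in $\Lc_{\le\eps}\cup\{\ell_i\}$ has $z$ in its closure. This cluster is contained in $\Cc_i$.

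Delete all loops of diameter larger than $\eps$ that meet $K^d$, except $\ell_1$ and $\ell_2$. The resulting configuration has two distinct clusters that touch. By the Mecke formula, deleting finitely many loops cannot map an event of positive probability into a null event. The whole-space case therefore completes the proof. \qed

\section{Stability and the exponent at criticality}\label{S:stable}

This section is devoted to the following statement.

\begin{proposition}\label{P:stable}
Let $\alpha\le\alpha_c$ and $0<\gamma<\gamma_0$. Suppose that $\pi_\alpha(r)\le r^{\gamma_0}$ for arbitrarily small values of $r$. Then there is $c>0$ such that, for all large $R$,
\[
\alpha_c(R)\ge\alpha+cR^{-(3-\gamma)_+}.
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{T:twoarm} and \ref{T:slow}, assuming Proposition \ref{P:stable}]
Take $\alpha=\alpha_c$. If the hypothesis held for some $\gamma_0>3$, then choosing $\gamma=3$ would contradict $\alpha_c(R)\to\alpha_c$. Hence $\pi_{\alpha_c}(r)\ge r^{3+o(1)}$. By Proposition \ref{P:upper}, the hypothesis holds for every $\gamma_0<3$, which gives Theorem \ref{T:slow}.
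\end{proof}

\begin{proof}[Proof of Proposition \ref{P:stable}]
Let $\alpha'\in[\alpha,\alpha+1]$. Couple $\Lc^\alpha\subset\Lc^{\alpha'}\subset\Lc^{\alpha+1}$, and call the loops of $\Lc^{\alpha'}\setminus\Lc^\alpha$ \emph{extra}. An \emph{$\eps$-model} consists of $\Lc^\alpha_{\ge\eps}$ together with the extra loops of diameter at least $\eps$ that belong to some deterministic family. It is an $\eps$-soup.

Fix $\gamma_1\in(\gamma,\gamma_0)$ and $\eta\in(0,1)$ with $(1-\eta)\gamma_0>(1+\eta)\gamma_1$. In the definition of $W$, take $k\ge\gamma_0/\eta$. Let $r$ be small, with $\pi_\alpha(4r)\le(4r)^{\gamma_0}$. We will prove by induction, for decreasing $\eps\le\eps_0$, the statement
\[
S(\eps):\qquad\P(T(r,1))\le(4^{\gamma_0}+1)r^{\gamma_0}\quad\text{for every $\eps$-model}.
\]
The constant $\eps_0$ is chosen below. In Steps 1 and 2, we assume $S(\eps')$ for all $\eps'\in[2\eps,\eps_0]$.

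\emph{Step 1: two arms at small scales.}
Let $\rho=r^\eta$ and $b=r\rho$. Consider a model that contains all extra loops of diameter at least $1/2$ and satisfies $\P(T(b,\rho))\le(4^{\gamma_0}+1)r^{\gamma_0}$. If $r$ was chosen small enough, then
\begin{equation}\label{E:block}
\E_\beta[\one_{T(b,1/4)}W(B_b)]\le b^{\gamma_1}W(\beta)\qquad\text{for all }\beta.
\end{equation}
For $|\beta|\ge1/b$, this follows from Lemma \ref{L:markov}(c). For $|\beta|<1/b$, H\"older's inequality and Lemma \ref{L:markov}(a),(b) bound the left side by
\[
C\,\P_\beta(T(b,\rho))^{1-\eta}\le CW(\beta)(r^{\gamma_0}+\rho^k)^{1-\eta}\le b^{\gamma_1}W(\beta).
\]

Now let $s\ge\eps/2$, and consider an $\eps$-model that contains all extra loops of diameter at least $2s$. Let $d\le1/8$. Apply the Markov property and \eqref{E:block} in the balls $B(x,4db^i)$, for as long as their radii exceed a large multiple of $s$. The hypothesis of \eqref{E:block} in the $i$-th ball is given by $S(\eps')$ with $\eps'=\eps/(4db^i\rho)\in[2\eps,\eps_0]$. We obtain
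\begin{equation}\label{E:arms}
\P(T(x;5s,d))\le C_1(s/d)^{\gamma_1},
\end{equation}
where $C_1$ depends on $r$ and $\eps_0$, but not on $\eps$ or $\alpha'$.

\emph{Step 2: removing the extra loops.}
Let $A=A(0;r,1)$ and $A^\circ=A(0;3r/2,3/4)$. Fix $\delta>0$, and call a loop \emph{big} if its diameter is at least $\delta$. We claim that, outside an event of probability
\begin{equation}\label{E:error}
C_2(\alpha'-\alpha)\,\eps^{-(3-\gamma)_+},
\end{equation}
no big extra loop meets $A$, and any two big loops that are $A^\circ$-connected in $\Lc^{\alpha'}_{\ge\eps}$ are $A$-connected in $\Lc^\alpha$. Here $C_2$ depends on $r$, $\delta$ and $\eps_0$.

Set $s_j=2^{-j}$ and $d_j=j^{-2}$. Choose $j_1$ so large that $\sum_{j\ge j_1}2d_j\le r/4$ and $15s_j\le3d_j\le\delta$ for all $j\ge j_1$. An extra loop of diameter at least $2s_{j_1}$ meets $A$ with probability at most $C(\alpha'-\alpha)$. We remove the smaller extra loops scale by scale, starting from the index $J$ with $s_J\le\eps<2s_J$ and ending at $j_1$. At the same time we enlarge the region: $U_J=A^\circ$ and $U_{j-1}=U_j^{2d_j}\subset A$.

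At stage $j$, consider the extra loops with diameter in $[s_j,2s_j)$. First discard those that avoid $U_j$; this does not affect $U_j$-connections. Cover $U_j$ by $O(s_j^{-3})$ balls $B(x,s_j)$ centred in $U_j$. Then remove the remaining loops of this size that meet each ball, one ball at a time.

Suppose that the removal at $x$ destroys the $U_{j-1}$-connection between two big loops. Then some loop was removed, which has probability at most $C(\alpha'-\alpha)$. Moreover, in the model that remains, two distinct $U_{j-1}$-clusters meet $B(x,3s_j)$ and each contains a big loop. By \eqref{E:local}, $T(x;5s_j,d_j)$ holds in that model, which is independent of the removed loops. By \eqref{E:arms}, the total probability of such a failure is at most
\[
C(\alpha'-\alpha)\sum_{j\le J}2^{j(3-\gamma_1)}j^{2\gamma_1}.
\]
This proves the claim.

\emph{Step 3: closing the induction.}
Fix $\tau\le r^{\gamma_0}/3$, to be specified in Step 4. Let $\Kc$ be an $\eps$-model. We choose the constants in the following order.
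\begin{itemize}
\item Choose $\delta$ so that, with probability at least $1-\tau$, every chain of $\Kc$ crossing $A$ has a loop that is $A^\circ$-connected in $\Kc$ to two big loops, one meeting $B_{2r}$ and one meeting $\bar B_{1/2}^c$. For this, apply Corollary \ref{C:anchor} with $d=r/8$ at both ends of a path crossing $A(0;7r/4,5/8)$.
\item Choose $\eps_0$ so that, with probability at least $1-\tau$, any two big loops that are $A$-connected in $\Lc^\alpha$ are $A$-connected in $\Lc^\alpha_{\ge\eps_0}$. This is possible because chains are finite.
\item Given $\eps_*\le\eps_0$, set $\alpha'=\alpha+c\,\eps_*^{(3-\gamma)_+}$, with $c$ so small that \eqref{E:error} is at most $\tau$ for all $\eps\ge\eps_*$.
\end{itemize}

Let $\eps\in[\eps_*,\eps_0]$. Outside an event of probability $3\tau$, each $A$-cluster of $\Kc$ that crosses $A$ contains two big loops of $\Lc^\alpha$ as above, and these are $A$-connected in $\Lc^\alpha$. They belong to an $A$-cluster of $\Lc^\alpha$ that crosses $A'=A(0;2r,1/2)$. Since $\Lc^\alpha_{\ge\eps_0}\subset\Kc$, distinct $A$-clusters of $\Kc$ give distinct $A$-clusters of $\Lc^\alpha$.

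So $T(r,1)$ for $\Kc$ implies $T(2r,1/2)$ for $\Lc^\alpha$, up to probability $3\tau$. This proves $S(\eps)$. The induction hypothesis is empty when $\eps>\eps_0/2$, so the conclusions of this step hold for all $\eps\in[\eps_*,\eps_0]$.

\emph{Step 4: absence of percolation.}
By a Peierls argument, there is $\tau_1=\tau_1(r)>0$ with the following property. A translation invariant Poisson soup of loops of diameter at most $1$ has no unbounded cluster if it crosses $A$ with probability at most $2\tau_1$.

By Corollary \ref{C:sub}(b), there is $\delta_1\le1$ such that $\Lc^\alpha_{\le\delta_1}$ crosses $A'$ with probability at most $\tau_1$. Let $p_1>0$ be the probability that no loop of $\Lc^{\alpha+1}$ of diameter larger than $\delta_1$ meets $A$. This event is independent of the smaller loops. The constants $\tau_1$ and $p_1$ do not depend on $\tau$, so in Step 3 we may require $3\tau\le\tau_1p_1$.

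Apply Step 3 to $\Kc=\Lc^{\alpha'}_{\ge\eps_*}$, and condition on the event of probability $p_1$. The loops of $\Lc^{\alpha'}$ with diameter in $[\eps_*,\delta_1]$ cross $A$ with probability at most $\tau_1+3\tau/p_1\le2\tau_1$. Hence they do not percolate. By scaling, $\alpha_c(\delta_1/\eps_*)\ge\alpha'$, which is the desired bound.
\end{proof}

\end{document}
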